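\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\renewcommand{\P}{{\mathbb P}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ub}{\overline{u}}
\newcommand{\chib}{\overline{\chi}}
\newcommand{\phib}{\overline{\varphi}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix} #1 & #2 \\ #3 & #4 \end{smallmatrix}\right)}
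\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Symb}{Symb}

\title[Washington's theorem at $5$]{Boundary symbols and Washington's theorem for twists of $5$-power conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the $\ell$-adic valuations of the central $L$-values of a weight two newform twisted by characters of $5$-power conductor, where $\ell \nmid 10$. For large conductors, these valuations are bounded below by the depth of a congruence with a boundary symbol, and the analogue of Washington's theorem predicts equality for all but finitely many twists. Under a splitting condition on $\ell$, we prove this for the even twists of every newform of nebentype $\left(\frac{\cdot}{5}\right)$, and for the odd twists of every newform of trivial nebentype. The level and the residual representation are arbitrary. For an elliptic curve over $\Q$ the condition reads $\ell \not\equiv \pm 1 \pmod{20}$. At such primes of good reduction and large Galois image, we deduce that the minus part of the $\ell$-primary Selmer group stabilizes along $\Q(\mu_{5^\infty})$.
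\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}
Let $p$ and $\ell$ be distinct odd primes. Washington \cite{Washington} proved that the $\ell$-part of the class number stays bounded in the cyclotomic $\Z_p$-extension of an abelian field. The heart of his theorem is a statement about $L$-values:\ for an odd Dirichlet character $\theta$, the number $L(\theta\chi,0)$ is an $\ell$-adic unit for all but finitely many even characters $\chi$ of $p$-power conductor.

Our subject is the corresponding statement for a newform $f = \sum a_m q^m$ of weight $2$, level $N$ and nebentype $\ve$. Fix embeddings of $\overline{\Q}$ into $\C$ and into $\overline{\Q}_\ell$. Let $K_f$ be the coefficient field of $f$, let $\O$ be the ring of integers of its completion, and let $\varpi$ be a uniformizer of $\O$. For a primitive character $\chi$ of sign $\pm$, put
$$
\Lambda(f,\chi) = \frac{\tau(\chib)\, L(f,\chi,1)}{\Omega_f^\pm}.
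$$
Here $\tau(\chib)$ is the Gauss sum, and the periods are chosen so that the values of the modular symbols $\varphi_f^\pm$ generate $\O$.

These numbers need not be units. A boundary symbol is a modular symbol which comes from a function on the cusps of $X_1(N)$, and its twists by characters of large $p$-power conductor all vanish. Let $\mu^\pm(f)$ be the largest integer $t$ for which $\varphi_f^\pm$ is congruent to a boundary symbol modulo $\varpi^t$. Then
\begin{equation}
\label{eqn:lower}
\ord_\varpi \Lambda(f,\chi) \geq \mu^\pm(f)
\end{equation}
for all such characters. This source of divisibility appears in the work of Stevens \cite{Stevens}, and Bella\"iche and Pollack \cite{BP} use it to bound $\mu$-invariants when $\ell=p$. The natural analogue of Washington's theorem says that there is no other source.

\begin{question}
\label{q:main}
Is \eqref{eqn:lower} an equality for all but finitely many $\chi$ of $p$-power conductor?
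\end{question}

By Rohrlich \cite{Rohrlich}, almost all of the $\Lambda(f,\chi)$ are non-zero. Much less is known modulo $\varpi$; see Vatsal's survey \cite{Vatsal-ICM}. Ash and Stevens \cite{AS} find non-vanishing twists when the conductor is allowed to move freely, and Lee and Sun \cite{LS} count such twists on average over conductors. When $f$ is congruent to an Eisenstein series, the twists of one sign can often be reduced to Washington's theorem itself \cite{RW,Vatsal-canonical}. For anticyclotomic twists one has Vatsal's theorem \cite{Vatsal-anti}. Kim and Sun \cite{KS} approach the cyclotomic problem through the homology classes of modular symbols with $p$-power denominators, and the recent preprint \cite{Cusp} ties it to a conjecture on the distribution of cusps.

A specific difficulty appears once $p \geq 5$. The group $\Z_p^\times$ then contains irrational roots of unity $\eta$, and one has to exclude cancellation between the values of a modular symbol at $a/p^n$ and at $\eta a/p^n$. Washington excludes the analogous cancellation with Kronecker's equidistribution theorem, for which no modular substitute is available. To our knowledge, Question \ref{q:main} has not been answered, for either sign, in any residually irreducible case with $p\geq 5$.

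\subsection{The prime $5$}
Take $p=5$, and write $\ve_5 = \left(\frac{\cdot}{5}\right)$. We consider a newform $f$ together with a sign $s$ such that
\begin{equation}
\label{quad}
\tag{Quad}
(\ve,s) = (\ve_5,+) \quad \text{or} \quad (\ve,s) = (1,-).
\end{equation}
Set $\KK = K_f$ in the first case and $\KK = K_f(\sqrt{-1})$ in the second. This is a CM field, and we denote maximal real subfields by a superscript $+$. Our condition on the chosen prime above $\ell$ is:
\begin{equation}
\label{nonsplit}
\tag{Nonsplit}
\KK(\mu_5)^+ \text{ and } \KK^+(\sqrt5) \text{ have different closures in } \overline{\Q}_\ell.
\end{equation}
If $\sqrt5 \notin \KK^+$, then $\KK(\mu_5)^+/\KK^+$ is cyclic of degree $4$, and \eqref{nonsplit} fails only at the primes of $\KK^+$ which split completely in this extension. It then holds for three quarters of all primes.

\begin{thm}
\label{thm:main}
Let $\ell \nmid 10$, and assume \eqref{quad} and \eqref{nonsplit}. Then
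$$
\ord_\varpi \Lambda(f,\chi) = \mu^{s}(f)
$$
for all but finitely many characters $\chi$ of $5$-power conductor and sign $s$.
\end{thm}

For nebentype $\ve_5$, this includes the characters of the cyclotomic $\Z_5$-extension of $\Q$, and so it is the exact analogue of Washington's theorem in that tower. Either $5$ or $\ell$ may divide $N$, and the residual representation may be reducible. When $K_f = \Q$ we have $\KK(\mu_5)^+ = \Q(\mu_{20})^+$, which gives the following.

\begin{cor}
\label{cor:ell}
Let $f$ be the newform of an elliptic curve over $\Q$, and let $\ell \nmid 10$ satisfy $\ell \not\equiv \pm1 \pmod{20}$. Then $\ord_\ell \Lambda(f,\chi) = \mu^-(f)$ for all but finitely many odd characters $\chi$ of $5$-power conductor.
\end{cor}

These results fall short of a complete answer to Question \ref{q:main}. We do not settle it for any $p \geq 7$. At $p=5$ we do not reach the primes excluded by \eqref{nonsplit}, nor the even twists of an elliptic curve over $\Q$.

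Here is an outline of the proof. We subtract a boundary symbol from $\varphi_f^s$, divide by $\varpi^{\mu^s(f)}$ and reduce modulo $\varpi$. The resulting symbol $\phib$ is not a boundary symbol at any congruence level. The characters of sign $s$ come in pairs $\{\chi,\chi\ve_5\}$. Under our two hypotheses, the functional equation and the decomposition group at $\ell$ together interchange the members of each pair, so that both have the same valuation. An exceptional character therefore brings its partner with it, and this removes the irrational roots of unity. What remains is the vanishing of certain symbols at the fractions $a/p^n$, for $n$ in an infinite set over which we have no control.

We then look at fractions of the shape $b + r/p^n$, with $b \in \Z[1/p]$ and $r \in \Z$ fixed, and let $n$ tend to infinity through this set. In the limit we obtain a new symbol, of higher level, which vanishes on a set of fractions containing \emph{all} powers of $p$ as denominators. A short calculation with two hyperbolic matrices shows that this symbol is zero in a $p$-adic neighbourhood of $\infty$. Letting $r$ vary, and appealing to Ihara's lemma, we find that $\phib$ is a boundary symbol after all. This part of the argument works for every odd $p$ with $\ell \nmid p-1$, and we present it in that generality.

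\subsection{Selmer groups}
Let $F_n = \Q(\mu_{5^n})$. A superscript $-$ on a Galois module denotes the part on which complex conjugation acts by $-1$.

\begin{thm}
\label{thm:selmer}
Let $E/\Q$ be an elliptic curve. Let $\ell \geq 7$ be a prime of good reduction with $\ell \not\equiv \pm1 \pmod{20}$, and assume that the image of the $\ell$-adic representation of $E$ contains $\SL_2(\Z_\ell)$. Then restriction
$$
\Sel_{\ell^\infty}(E/F_{n-1})^- \longrightarrow \Sel_{\ell^\infty}(E/F_n)^-
$$
is an isomorphism for all large $n$. The same holds for the minus parts of the $\ell$-primary Tate--Shafarevich groups.
\end{thm}

This follows from Corollary \ref{cor:ell} and a theorem of Bullach and Honnor \cite{BH}, which rests on Kato's Euler system.

Section \ref{sec:symbols} collects what we need about modular symbols. Theorem \ref{thm:main} is proved in Section \ref{sec:analytic}, and Theorem \ref{thm:selmer} in Section \ref{sec:algebraic}. The appendix contains the form of Ihara's lemma which we use.

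\section{Modular symbols and twisted $L$-values}
\label{sec:symbols}

\subsection{Modular symbols and boundary symbols}
Write $\Delta_0$ for the group of divisors of degree zero on $\P^1(\Q)$, and let $R$ be a ring. The group $\GL_2(\Q)$ acts on additive maps $\Phi : \Delta_0 \to R$ by $(g\Phi)(D) = \Phi(g^{-1}D)$. For a congruence subgroup $\Gamma$, we denote the $\Gamma$-invariant maps by $\Symb(\Gamma,R)$. We abbreviate
$$
[x]_\Phi = \Phi(\{\infty\}-\{x\}).
$$

For $\Phi \in \Symb(\Gamma,R)$ and $\gamma \in \Gamma$, the value
$$
h_\Phi(\gamma) = \Phi(\{x\} - \{\gamma x\})
$$
does not depend on $x \in \P^1(\Q)$. It follows that $h_\Phi : \Gamma \to R$ is a homomorphism which kills every parabolic element. A $\Gamma$-invariant function $\beta : \P^1(\Q) \to R$ defines the \emph{boundary symbol} $\partial\beta(\{x\}-\{y\}) = \beta(x)-\beta(y)$. The symbol $\Phi$ is of this form exactly when $h_\Phi = 0$; in that case one can take $\beta(x) = -[x]_\Phi$.

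\subsection{The adelic action}
Let $\F$ be the residue field of $\overline{\Q}_\ell$, and set
$$
\MM = \bigcup_{L \geq 1} \Symb(\Gamma(L),\F).
$$
Let $\BB \subseteq \MM$ consist of the $\Phi$ for which $h_\Phi$ vanishes on some $\Gamma(L)$. Both spaces are stable under $\GL_2(\Q)$. By strong approximation, the action of $\SL_2(\Q)$ extends uniquely to an action of $\SL_2(\A_f)$ with open stabilizers, and this action preserves $\BB$.

We write $\SL_2(\A_f) = G_p \times G^p$ with $G_p = \SL_2(\Q_p)$, and $\widehat{\Z} = \Z_p \times \widehat{\Z}^p$. Let $G_p(a) \subseteq \SL_2(\Z_p)$ and $G^p(M) \subseteq \SL_2(\widehat{\Z}^p)$ be the principal congruence subgroups of levels $p^a$ and $M$, where $p \nmid M$. Put
$$
\Gamma_{M} = \{\gamma \in \SL_2(\Z[1/p]) : \gamma \equiv 1 \bmod M\}.
$$
On a vector fixed by $G^p(M)$, an element of $\Gamma_M$ acts through its image in $G_p$.

Finally, let
$$
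u(x) = \mat{1}{x}{0}{1} \quad \text{and} \quad \ub(x) = \mat{1}{0}{x}{1}.
$$
We add a subscript $p$ or a superscript $p$ when these matrices are taken in $G_p$ or in $G^p$. Undecorated matrices lie in $\SL_2(\Q)$. If $\Phi$ is fixed by $u(1)$, then it is fixed by $u(\widehat{\Z})$, and so
\begin{equation}
\label{eqn:up}
u(b)\Phi = u_p(b)\Phi \quad \text{for } b \in \Z[1/p].
\end{equation}

\subsection{The symbols of a newform}
Let $\xi_f(\{x\}-\{y\}) = 2\pi i\int_y^x f(z)\,dz$, and let $\xi_f^\pm$ be its components under $\iota = \mat{-1}{0}{0}{1}$. By Shimura \cite{Shimura}, there are periods $\Omega_f^\pm$ for which $\varphi_f^\pm = \xi_f^\pm/\Omega_f^\pm$ lies in $\Symb(\Gamma_1(N),K_f)$. Moreover, $\sigma \circ \varphi_f^\pm$ is proportional to $\varphi^\pm_{f^\sigma}$ for each $\sigma \in \Gal(\overline{\Q}/\Q)$. As in \cite{BP}, we scale the periods so that the values of $\varphi_f^\pm$ generate $\O$.

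For $\chi$ primitive of conductor $p^n$ and sign $\pm$, Birch's formula gives
\begin{equation}
\label{eqn:birch}
\Lambda(f,\chi) = -\sum_{a \bmod p^n} \chib(a)\, [a/p^n]_{\varphi_f^\pm}.
\end{equation}
The same sum formed with $\varphi_f^\mp$ is zero.

The homomorphism $h_{\varphi_f^\pm} : \Gamma_1(N) \to \O$ is non-zero by the Eichler--Shimura isomorphism. By the criterion for boundary symbols given above, its values generate the ideal $\varpi^{\mu^\pm(f)}\O$.

\section{Analytic results}
\label{sec:analytic}

Until Section \ref{sec:five}, the odd prime $p$, the nebentype $\ve$ and the sign $s$ are arbitrary, and we assume that
$$
\ell \nmid p(p-1).
$$
We write $\varphi = \varphi_f^s$, $\mu = \mu^s(f)$ and $e = \ord_p N$. A character of $\Z_p^\times$ is called \emph{wild} if its order is a power of $p$, and \emph{tame} if its order divides $p-1$.

\subsection{Lower bounds}
By the definition of $\mu$, we may write
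\begin{equation}
\label{eqn:decomp}
\varphi = \partial\beta + \varpi^\mu \varphi',
\end{equation}
where $\beta$ and $\varphi'$ are $\O$-valued and $\Gamma_1(N)$-invariant. Let $\phib \in \MM$ be the reduction of $\varphi'$. Note that $h_{\phib}$ is non-zero on $\Gamma_1(N)$.

\begin{prop}
\label{prop:lower}
Let $\chi$ be primitive of conductor $p^n$ with $n>e$. Then
$$
\sum_{a \bmod p^n} \chib(a)\,[a/p^n]_{\varphi'} =
\begin{cases}
-\varpi^{-\mu}\Lambda(f,\chi) & \text{if $\chi$ has sign $s$,}\\
0 & \text{otherwise.}
\end{cases}
$$
In particular, $\ord_\varpi\Lambda(f,\chi) \geq \mu$ when $\chi$ has sign $s$.
\end{prop}

\begin{proof}
For $p \nmid a$, the $\Gamma_1(N)$-orbit of $a/p^n$ depends only on $a$ modulo $p^e$. As $\chi$ is primitive and $n>e$, the symbol $\partial\beta$ contributes nothing to the sum in \eqref{eqn:birch}.
\end{proof}

To show that this bound is attained, we must know that nothing more can be removed from $\phib$ by raising the level, or by deleting the Euler factor at $p$. Set
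$$
\mathcal D = 1 - \frac1p\sum_{j=0}^{p-1} u(j/p).
$$

\begin{lemma}
\label{lemma:notboundary}
Neither $\phib$ nor $\mathcal D\phib$ lies in $\BB$.
\end{lemma}

\begin{proof}
Suppose that $\phib \in \BB$. Then $\{\pm1\}\cdot\ker h_{\phib}$ is a congruence subgroup which contains $-1$ and all $\SL_2(\Z)$-conjugates of $u(N)$. By the theorem of Fricke and Wohlfahrt \cite{Wohlfahrt}, such a subgroup contains $\Gamma(N)$. Hence $h_{\phib}(\gamma^2)=0$ for $\gamma \in \Gamma(N)$, and since $\ell$ is odd, $h_{\phib}$ kills $\Gamma(N)$. It also kills $u(1)$, and therefore all of $\Gamma_1(N)$. This is a contradiction.

Next, let $\alpha = \mat{p}{0}{0}{1}$, and let $V$ be the operator $\Phi \mapsto \alpha^{-1}\Phi$. With the convention that $\ve(p)=0$ when $p \mid N$, we have
$$
\sum_{p \nmid m} a_mq^m = f(z) - a_pf(pz) + \ve(p)\,p\,f(p^2z).
$$
Thus $\mathcal D\varphi = P(V)\varphi$, where $P(X) = 1 - a_pp^{-1}X + \ve(p)p^{-1}X^2$. By \eqref{eqn:decomp}, the homomorphism $h$ attached to $(\mathcal D - P(V))\varphi'$ vanishes on a congruence subgroup. Therefore $\mathcal D\phib \equiv P(V)\phib \pmod{\BB}$.

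Suppose that $\mathcal D\phib \in \BB$. As $P(0)=1$, the vectors $V^j\phib$ with $j \geq 0$ then span a finite-dimensional subspace of $\MM/\BB$, on which $V$ is bijective. The elements of $G_p$ which fix this subspace pointwise form an open subgroup normalized by $\alpha$. Such a subgroup contains $u_p(\Q_p)$ and $\ub_p(\Q_p)$, so it is all of $G_p$. Proposition \ref{prop:ihara} now gives $\phib \in \BB$, which we have just excluded.
\end{proof}

\subsection{A rigidity theorem}
Fix $m \geq 1$ and a primitive $p^m$-th root of unity $\zeta \in \F$. Let
$$
\MM_\zeta = \{\Phi \in \MM : u_p(p^{-m})\Phi = \zeta\Phi\}.
$$
This space is stable under $G^p$. If $\ord_p x = -m$, then $u_p(x)$ acts on it by a scalar different from $1$.

\begin{thm}
\label{thm:rigid}
Let $\Psi \in \MM_\zeta$ be fixed by $u(1)$, and let $a_0$ be an integer prime to $p$. Suppose that, for infinitely many $n$,
\begin{equation}
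\label{eqn:vanish}
[a/p^n]_\Psi = 0 \quad \text{for all integers } a \equiv a_0 \pmod{p^m}.
\end{equation}
Then $\Psi \in \BB$.
\end{thm}

Let $\mathcal S$ be the set of these $n$. By compactness we may shrink $\mathcal S$ so that $p^n$ converges to some $\kappa \in (\widehat{\Z}^p)^\times$ as $n \to \infty$ in $\mathcal S$. Our first step trades the thin set $\mathcal S$ for all of $\Q_p$.

\begin{lemma}
\label{lemma:limit}
For an integer $r \equiv a_0 \pmod{p^m}$, put $\Psi_r = \Psi - \ub^p(-\kappa/r)\Psi$. Then
$$
[0]_{u_p(b)\Psi_r} = 0 \quad \text{for all } b \in \Q_p.
$$
\end{lemma}

\begin{proof}
For $x \in \Q^\times$, the matrix $\ub(1/x)$ fixes $0$ and sends $\infty$ to $x$. This gives Manin's three-term relation \cite{Manin} in the form
$$
[0]_\Phi = [x]_\Phi + [0]_{\ub(-1/x)\Phi} \qquad (\Phi \in \MM).
$$
Take $b \in \Z[1/p]$ and apply this to $\Phi = u_p(b)\Psi$ and $x = r/p^n$, with $n \in \mathcal S$ large. By \eqref{eqn:up} and \eqref{eqn:vanish},
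$$
[x]_\Phi = [(r-bp^n)/p^n]_\Psi = 0.
$$
Further, $\ub(-p^n/r)$ tends to $1$ in $G_p$ and to $\ub^p(-\kappa/r)$ in $G^p$. As the stabilizer of $\Phi$ is open, we obtain $[0]_\Phi = [0]_{\ub^p(-\kappa/r)\Phi}$. Since $G_p$ and $G^p$ commute, this is the assertion for $b$. The general case follows because $\Z[1/p]$ is dense in $\Q_p$.
\end{proof}

The second step shows that a symbol with this vanishing property is zero near $\infty$. It is important that the neighbourhood does not depend on the level away from $p$. The device of using units of $\Z[1/p]$ which are congruent to $1$ modulo a chosen integer is familiar from the congruence subgroup problem \cite{Serre-CSP,Vaserstein}.

\begin{prop}
\label{prop:near}
Let $\Phi \in \MM_\zeta$ be fixed by $G_p(a)$, with $a \geq 1$. Suppose that $[0]_{u_p(b)\Phi}=0$ for all $b \in \Q_p$. Then $[v]_\Phi = 0$ for every $v \in \Q$ with $\ord_p v \leq -(a+m)$.
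\end{prop}

\begin{proof}
Choose $M$ prime to $p$ such that $G^p(M)$ fixes $\Phi$. Let $\VV$ be the space of $\Phi' \in \MM$ with $[b]_{\Phi'} = 0$ for all $b \in M\Z[1/p]$. For such $b$ we have $u(-b)\Phi = u_p(-b)\Phi$, and so $\Phi \in \VV$. The upper triangular matrices in $\Gamma_M$ fix $\infty$ and permute $M\Z[1/p]$. Hence they preserve $\VV$.

Put $b = Mp^{2\ord_p v + m}$, so that $\ord_p b < \ord_p v$. Consider the projectors
$$
P_\infty = \begin{pmatrix} 0 & v \\ 0 & 1\end{pmatrix}, \qquad
P_b = \frac{1}{v-b}\begin{pmatrix} v & -vb \\ 1 & -b\end{pmatrix}.
$$
Both have as image the line $v \in \P^1(\Q)$, and their kernels are the lines $\infty$ and $b$. For $t = p^{-k}$, set
$$
\delta_\infty = t^{-1} + (t-t^{-1})P_\infty, \qquad \delta_b = t^{-1} + (t-t^{-1})P_b .
$$
These matrices have determinant $1$. The first fixes $\infty$ and $v$, and the second fixes $b$ and $v$. Choose $k \geq 1$ so that $p^k$ is congruent to $1$ modulo a sufficiently divisible integer prime to $p$. Then both matrices lie in $\Gamma_M$.

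The difference $P_b - P_\infty$ equals $\frac{1}{v-b}\mat{v}{-v^2}{1}{-v}$, and $\delta_\infty$ acts on its image by $t$. With $y = (1-t^{-2})/(v-b)$, we therefore have
$$
\delta_\infty^{-1}\delta_b =
\begin{pmatrix} 1+yv & -yv^2 \\ y & 1-yv \end{pmatrix}
= u\!\left(\frac{-yv^2}{1-yv}\right)
\begin{pmatrix} (1-yv)^{-1} & 0 \\ y & 1-yv\end{pmatrix}.
$$
Now $\ord_p y = -2\ord_p v - m$. So $\ord_p(yv^2) = -m$, while $y$ and $yv$ have valuation at least $a$. The last factor thus lies in $G_p(a)$. Since $\delta_\infty^{-1}\delta_b$ acts on $\Phi$ through its image in $G_p$, we conclude that
$$
\delta_b\Phi = \zeta'\,\delta_\infty\Phi \quad \text{for some } \zeta' \neq 1.
$$
Both $\Phi$ and $\delta_\infty\Phi$ lie in $\VV$, and so
\begin{align*}
\Phi(\{\infty\}-\{v\}) &= \Phi(\{b\}-\{v\}) = (\delta_b\Phi)(\{b\}-\{v\})\\
&= \zeta'(\delta_\infty\Phi)(\{b\}-\{v\}) = \zeta'(\delta_\infty\Phi)(\{\infty\}-\{v\})\\
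&= \zeta'\,\Phi(\{\infty\}-\{v\}).
\end{align*}
Hence $[v]_\Phi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Choose $a \geq 1$ such that $G_p(a)$ fixes $\Psi$, and put $c = a+m$. Let
$$
\UU = \{\infty\} \cup \{v \in \Q : \ord_p v \leq -c\}, \qquad
\Gamma' = \{\gamma \in \SL_2(\Z_{(p)}) : \gamma \equiv 1 \bmod p^c\}.
$$
Let $\NN$ be the space of those symbols in $\MM^{G_p(a)}$ which vanish on all divisors supported in $\UU$. The group $\Gamma'$ preserves $\UU$. It acts on $\MM^{G_p(a)}$ through its image in $G^p$, and this image is dense. Hence $\NN$ is stable under $G^p$.

Let $H \subseteq G^p$ be the stabilizer of $\Psi$ modulo $\NN$. It is open, and thus closed. By Lemma \ref{lemma:limit} and Proposition \ref{prop:near}, we have $\Psi_r \in \NN$ for each $r \equiv a_0 \pmod{p^m}$. That is, $H$ contains $\ub^p(-\kappa/r)$, and with it the closed subgroup $\ub^p(r^{-1}\widehat{\Z}^p)$ which this element generates. Every integer prime to $p$ divides some such $r$. So $H$ contains the lower unipotent subgroup of $\SL_2(\Q_q)$ for every prime $q \neq p$.

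Being open, $H$ also contains $u(x)$ for some $x \in \Q_q^\times$. It then contains the antidiagonal matrix $\ub(-1/x)u(x)\ub(-1/x) \in \SL_2(\Q_q)$, which conjugates the lower unipotent subgroup to the upper one. Thus $H$ contains each $\SL_2(\Q_q)$ with $q \neq p$, and so $H = G^p$.

In particular, $\gamma\Psi - \Psi \in \NN$ for all $\gamma \in \Gamma'$. It follows that
$$
h(\gamma) = \Psi(\{\infty\}-\{\gamma\infty\})
$$
defines a homomorphism $\Gamma' \to \F$. It kills the upper triangular matrices. It also kills $\ub(p^c\Z_{(p)})$, because this group is $\ell$-divisible. Every element of $\Gamma'$ is a product of matrices in $\Gamma'$ of these two kinds, so $h=0$. Since $\Gamma'$ contains $\Gamma(p^c)$, we get $\Psi \in \BB$.
\end{proof}

\subsection{Upper bounds}
We now return to $L$-values. The passage from multiplicative to additive characters in the next proof is the one used by Washington \cite{Washington} and Sinnott \cite{Sinnott}.

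\begin{thm}
\label{thm:upper}
For all but finitely many wild characters $\chi_w$, there is a tame character $\psi$ of sign $s$ such that $\ord_\varpi \Lambda(f,\psi\chi_w) = \mu$.
\end{thm}

\begin{proof}
Suppose not. We identify characters with their reductions to $\F$. By Proposition \ref{prop:lower}, for infinitely many $n$ there is a wild character $\chi_n$ of conductor $p^n$ such that
\begin{equation}
\label{eqn:bad}
\sum_{a \bmod p^n} \psi(a)\chi_n(a)\,[a/p^n]_{\phib} = 0
\end{equation}
for every tame $\psi$, of either sign.

Let $\F_Q$ be a finite field which contains the values of $\phib$ and the roots of unity of order $p(p-1)$. Put $m = \ord_p(Q-1)$, and assume that $n \geq 2m$. Raising \eqref{eqn:bad} to the power $Q^j$ replaces $\chi_n$ by $\chi_n^{Q^j}$. The powers of $Q$ are dense in $1+p^m\Z_p$, and $\chi_n^{p^m}$ generates the wild characters modulo $p^{n-m}$. Hence \eqref{eqn:bad} holds for \emph{every} character $\psi$ modulo $p^{n-m}$. As $\ell \nmid p(p-1)$, Fourier inversion gives
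$$
\sum_{t \bmod p^m} \chi_n(1+tp^{n-m})\,[a/p^n + at/p^m]_{\phib} = 0 \qquad (p \nmid a).
$$
Here $\chi_n(1+tp^{n-m}) = \eta^t$ for a primitive $p^m$-th root of unity $\eta$. Passing to an infinite set of $n$, we may assume that $\eta$ does not depend on $n$.

For $a \in (\Z/p^m\Z)^\times$, define
$$
\Phi_a = \sum_{t \bmod p^m} \eta^t\, u(-at/p^m)\phib .
$$
This symbol is fixed by $u(1)$, and by \eqref{eqn:up} it lies in $\MM_\zeta$ for $\zeta = \eta^{1/a}$. We have just shown that it satisfies \eqref{eqn:vanish} with $a_0 \equiv a$. By Theorem \ref{thm:rigid}, each $\Phi_a$ lies in $\BB$. On the other hand, the evaluation of Ramanujan sums gives
$$
\sum_{a \in (\Z/p^m\Z)^\times} \Phi_a = p^m\phib - p^{m-1}\sum_{j=0}^{p-1}u(j/p)\phib = p^m\,\mathcal D\phib.
$$
This contradicts Lemma \ref{lemma:notboundary}.
\end{proof}

\subsection{The case $p=5$}
\label{sec:five}
From now on $p=5$, and \eqref{quad} and \eqref{nonsplit} are in force. There are two tame characters of sign $s$, and their ratio is $\ve_5$. Condition \eqref{quad} ensures that both satisfy
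\begin{equation}
\label{eqn:square}
\psi^2\ve = \ve_5,
\end{equation}
and both take their values in $\KK$. We begin with the functional equation (cf.\ \cite{MTT}), in a form which involves only one period.

\begin{lemma}
\label{lemma:FE}
If $\chi$ has conductor $5^n$ with $n \geq \max(e,2)$, then $\Lambda(f,\chi)$ is a root of unity times $\Lambda(f,\chib\ve)$.
\end{lemma}

\begin{proof}
Write $N = 5^eN'$. Given $a$ prime to $5$, choose integers $a'$ and $b$ with $N'aa' + 5^nb = -1$, and set
$$
W = \begin{pmatrix} N'a' & b \\ 5^nN' & -N'a\end{pmatrix}.
$$
This is an Atkin--Lehner matrix of determinant $N'$. As the conductor of $\ve$ is prime to $N'$, the newform $f$ is an eigenvector of $W$ \cite[\S1]{AL}. The eigenvalue is a root of unity, because $W^2 \in N'\Gamma_0(N)$. The matrices attached to $a_1$ and $a_2$ differ by an element of $\Gamma_0(N)$ whose lower right entry is $a_1/a_2$ modulo $5^e$. So the eigenvalue has the form $w\,\ve(a)$, with $w$ independent of $a$.

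Since $W$ sends $a/5^n$ to $\infty$ and $\infty$ to $a'/5^n$, we obtain
$$
[a'/5^n]_{\xi_f} = -w\,\ve(a)\,[a/5^n]_{\xi_f}.
$$
Multiply by $\chib(a') = \chi(-N'a)$ and sum over $a$. By \eqref{eqn:birch}, the result is $\Lambda(f,\chi) = -w\,\chi(-N')\,\Lambda(f,\chib\ve)$.
\end{proof}

\begin{lemma}
\label{lemma:sigma}
There is a $\sigma \in \Gal(\overline{\Q}_\ell/\Q_\ell)$ with one of the following properties:
\begin{enumerate}
\item $\sigma$ fixes $\KK$ and inverts $\mu_{5^\infty}$;
\item $\sigma$ acts on $\KK$ by complex conjugation and fixes $\mu_{5^\infty}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{nonsplit}, some $\sigma_0 \in \Gal(\overline{\Q}_\ell/\Q_\ell)$ fixes $\KK^+(\sqrt5)$ but not $\KK(\mu_5)^+$. On each of $\KK$ and $\Q(\mu_5)$, it acts either trivially or by complex conjugation. It cannot act in the same way on both, for it would then fix $\KK(\mu_5)^+$. Let $\sigma$ be a limit point of the powers $\sigma_0^{5^j}$. It agrees with $\sigma_0$ on $\KK(\mu_5)$, and it acts on $\mu_{5^\infty}$ by $\pm1$.
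\end{proof}

\begin{prop}
\label{prop:pair}
If $\chi$ has sign $s$ and conductor $5^n$ with $n \geq \max(e,2)$, then
$$
\ord_\varpi\Lambda(f,\chi) = \ord_\varpi\Lambda(f,\chi\ve_5).
$$
\end{prop}

\begin{proof}
Write $\chi = \psi\chi_w$ with $\psi$ tame and $\chi_w$ wild. Take $\sigma$ as in Lemma \ref{lemma:sigma}, and note that it preserves valuations. If $\sigma$ fixes $K_f$, then $\sigma\Lambda(f,\chi) = \Lambda(f,\chi^\sigma)$ by \eqref{eqn:birch}.

In case (1), we have $\chi^\sigma = \psi\chib_w$. Lemma \ref{lemma:FE} replaces this character by $\overline{\psi}\chi_w\ve$ without changing the valuation, and $\overline{\psi}\chi_w\ve = \chi\ve_5$ by \eqref{eqn:square}.

In case (2) with $\ve=1$, the element $\sigma$ fixes $K_f = \KK^+$, and $\chi^\sigma = \overline{\psi}\chi_w = \chi\ve_5$.

There remains case (2) with $\ve = \ve_5$. Now $\chi^\sigma = \chi$, and $f^\sigma = \sum \overline{a}_mq^m$. We have $\overline{a}_m = \ve_5(m)a_m$ whenever $5 \nmid m$. This is standard for $m$ prime to $N$, and at a prime $q \mid N'$ it follows because $a_q = 0$ or $a_q^2 = \ve_5(q)$ \cite[Theorem 4.6.17]{Miyake}. Thus $L(f^\sigma,\chi,1) = L(f,\chi\ve_5,1)$. Since $\sigma\circ\varphi_f^+$ is proportional to $\varphi_{f^\sigma}^+$, there is a constant $C \in \C^\times$ with
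$$
\sigma\Lambda(f,\chi) = C\cdot\frac{\tau(\chib)}{\tau(\chib\ve_5)}\cdot\Lambda(f,\chi\ve_5)
$$
for all even $\chi$ of conductor $5^n$ with $n \geq 2$. By Theorem \ref{thm:upper}, the two sides are non-zero for some $\chi$, and so $C$ is algebraic. The Gauss sums are $\ell$-adic units. Hence
$$
\ord_\varpi\Lambda(f,\chi) = \ord_\varpi C + \ord_\varpi\Lambda(f,\chi\ve_5).
$$
Take a $\chi$ for which these valuations are finite, and add the same equation for $\chi\ve_5$. We find that $\ord_\varpi C=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $p=5$, the condition $\ell \nmid p(p-1)$ is just $\ell \nmid 10$. By Theorem \ref{thm:upper}, for all but finitely many $\chi$ of sign $s$, one of $\Lambda(f,\chi)$ and $\Lambda(f,\chi\ve_5)$ has valuation $\mu$. By Proposition \ref{prop:pair}, both do.
\end{proof}

\section{Algebraic results}
\label{sec:algebraic}

Let $E$ and $\ell$ be as in Theorem \ref{thm:selmer}. Let $f$ be the newform of $E$, and let $\Omega_E^\pm$ be the N\'eron periods. Put $\varphi_E^\pm = \xi_f^\pm/\Omega_E^\pm$; these symbols take rational values.

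\subsection{Periods}

\begin{lemma}
\label{lemma:periods}
We have $\ord_\ell(\Omega_E^-/\Omega_f^-) = \mu^-(f)$.
\end{lemma}

\begin{proof}
We must show that the values of $h = h_{\varphi_E^-}$ on $\Gamma_1(N)$ generate $\Z_\ell$. Since $E[\ell]$ is irreducible, $E$ is related to the optimal curve in its class by an isogeny of degree prime to $\ell$. The Manin constant of the optimal curve is prime to $\ell$, as $\ell^2 \nmid 4N$ \cite[Corollary 4.1]{Mazur}. So the values of $h$ on $\Gamma_0(N)$ generate $\Z_\ell$.

If $h$ were divisible by $\ell$ on $\Gamma_1(N)$, then $h(\gamma) \bmod \ell$ would depend only on the lower right entry of $\gamma \in \Gamma_0(N)$. This entry is unchanged by conjugation by $\iota$, whereas $h(\iota\gamma\iota) = -h(\gamma)$. Then $h$ would be divisible by $\ell$ on all of $\Gamma_0(N)$, which it is not.
\end{proof}

\subsection{Mazur--Tate elements}
Let $\mathcal G_n = \Gal(F_n/\Q)$, and let $\sigma_a \in \mathcal G_n$ raise roots of unity to the power $a$. Up to sign, the Mazur--Tate element of $E$ over $F_n$ is
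$$
\theta_n = \sum_{a \in (\Z/5^n\Z)^\times} \left([a/5^n]_{\varphi_E^+} + [a/5^n]_{\varphi_E^-}\right)\sigma_a .
$$
Write $\theta_n^\#$ for its image under $\sigma_a \mapsto \sigma_a^{-1}$. We use the following case of \cite[Theorem 1.4(b)]{BH}.

\begin{thm}[Bullach--Honnor]
\label{thm:BH}
Let $\ell>3$ be a prime of good reduction for $E$ such that $\mu_\ell \not\subseteq F_n$ and such that the image of the $\ell$-adic representation contains $\SL_2(\Z_\ell)$. Then $\theta_n^\#$ lies in the initial Fitting ideal of the $\Z_\ell[\mathcal G_n]$-module $\Sel_{\ell^\infty}(E/F_n)^\vee$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:selmer}]
The order of $\mathcal G_n$ is prime to $\ell$. So there is an idempotent $e_n \in \Z_\ell[\mathcal G_n]$ which cuts out the odd characters of conductor exactly $5^n$, and it satisfies $e_n^\# = e_n$. For such a character $\chi$, equation \eqref{eqn:birch} gives
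$$
\chi(\theta_n^\#) = -\Lambda(f,\chi)\,\Omega_f^-/\Omega_E^- .
$$
By Corollary \ref{cor:ell} and Lemma \ref{lemma:periods}, this is an $\ell$-adic unit once $n$ is large. Thus $e_n\theta_n^\#$ is a unit of $e_n\Z_\ell[\mathcal G_n]$. A module is annihilated by its initial Fitting ideal, and so Theorem \ref{thm:BH} yields
$$
e_n\Sel_{\ell^\infty}(E/F_n) = 0 .
$$
In other words, $\Gal(F_n/F_{n-1})$ acts trivially on $\Sel_{\ell^\infty}(E/F_n)^-$. As $[F_n:F_{n-1}]$ is prime to $\ell$, restriction identifies $\Sel_{\ell^\infty}(E/F_{n-1})$ with the invariants of this group. This proves the first assertion. The $\ell$-primary Tate--Shafarevich group is a quotient of the Selmer group, so it too is killed by $e_n$, and the same argument applies to it.
\end{proof}

\appendix

\section{Ihara's lemma}

The following statement is a form of Ihara's lemma, and its proof follows the classical one (see \cite{Ribet}). We give the details because we need it for symbols of arbitrary level at $p$, and without localizing away from Eisenstein ideals.

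We use two standard facts about $\Gamma_M$. Let $\alpha = \mat{p}{0}{0}{1}$. First, $\Gamma_M$ is the amalgam of $\Gamma(M)$ and $\alpha\Gamma(M)\alpha^{-1}$ along their intersection \cite[II.1.4]{Serre-trees}. Second, every subgroup of finite index in $\SL_2(\Z[1/p])$ contains some $\Gamma_{M'}$ \cite{Mennicke,Serre-CSP}.

\begin{lemma}
\label{lemma:H2}
If $\ell \nmid 2p$, then $H^2(\SL_2(\Z/p^a\Z),\F) = 0$ for all $a \geq 1$.
\end{lemma}

\begin{proof}
The kernel of reduction modulo $p$ is a $p$-group, so we may take $a=1$. A Sylow $\ell$-subgroup $S$ of $\SL_2(\F_p)$ is cyclic, and it is inverted by an element of its normalizer. This element acts on $H^2(S,\F)$ by $-1$. Restriction to $S$ is injective and lands in the invariants of the normalizer, which are zero.
\end{proof}

\begin{prop}
\label{prop:ihara}
If $\ell \nmid 2p(p-1)$, then $\MM/\BB$ has no non-zero vector fixed by $G_p$.
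\end{prop}

\begin{proof}
Let $\Phi \in \MM$ be fixed by $G_p$ modulo $\BB$, and choose $M_0$ such that $G^p(M_0)$ fixes $\Phi$. The orbit of $\Phi$ under $\Gamma(M_0)$ is finite, and it is contained in $\Phi+\BB$. We have $h_{g\Phi}(\gamma) = h_\Phi(g^{-1}\gamma g)$. So there are $a \geq 1$ and a multiple $M$ of $M_0$, prime to $p$, such that $h_\Phi$ is defined on $\Gamma(Mp^a)$ and is invariant there under conjugation by $\Gamma(M)$. By Lemma \ref{lemma:H2} and the inflation-restriction sequence, it extends from $\Gamma(Mp^a)$ to a homomorphism $h_0 : \Gamma(M) \to \F$.

The symbol $\alpha^{-1}\Phi$ satisfies the same hyp as $\Phi$. After enlarging $M$ and $a$, we therefore obtain a second homomorphism $h_1 : \alpha\Gamma(M)\alpha^{-1} \to \F$ such that $h_0 = h_1 = h_\Phi$ on $\Gamma(Mp^a)$. The quotient of $\Gamma(M) \cap \alpha\Gamma(M)\alpha^{-1}$ by $\Gamma(Mp^a)$ has order $p-1$ times a power of $p$, which is prime to $\ell$. Hence $h_0$ and $h_1$ agree on the whole intersection, and they extend to a homomorphism $\Gamma_M \to \F$.

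The image of this homomorphism is finite, since $\Gamma_M$ is finitely generated. Its kernel thus contains some $\Gamma_{M'}$. Then $h_\Phi$ vanishes on $\Gamma(MM'p^a)$, and $\Phi \in \BB$.
\end{proof}

\end{document}
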